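\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\e}{\mathrm{e}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent\emph{Proof:} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}

\noindent\textbf{\Large Hearing the shape of a planar domain\\[.2em] from its Robin spectra}

\begin{quote}
We ask whether a planar domain is determined by the eigenvalues of its Robin Laplacian when the boundary parameter is allowed to vary. We prove that every bounded simply connected domain with a real-analytic boundary is so determined among all smooth domains, and that the same holds for a generic smooth simply connected domain. Neither symmetry nor convexity is required. The proof uses only the low-lying eigenvalues for a strongly attractive boundary, known up to an error tending to zero. We also show that two non-congruent simply connected analytic domains have the same spectrum for at most finitely many non-negative values of the parameter, and we treat the exterior of an obstacle.
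\end{quote}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

How much of the geometry of a membrane or a quantum dot is recorded in its frequencies is an old question, made popular by Kac \cite{Kac}. For a Dirichlet or Neumann boundary there are non-congruent polygons with the same spectrum \cite{GWW}. Uniqueness results for smooth boundaries concern special shapes, notably generic analytic domains with a mirror symmetry, compared within that class \cite{Z}, and nearly circular ellipses \cite{HZ}.

The Robin condition $\partial f/\partial n=\beta f$ provides a whole family of spectra. Arendt, ter Elst and Kennedy \cite{AEK} showed that the transplantation behind the polygonal examples fails for it, and no pair of Robin isospectral planar domains appears to be known. On the other hand, Gordon, Herbrich and Webb \cite{GHW} constructed non-isometric manifolds with boundary, flat surfaces among them, which are isospectral for \emph{all} values of $\beta$ at once. Whether two planar domains can behave in this way has, to our knowledge, remained open even for analytic convex domains. The positive results we know of concern special shapes or deformations, see for instance \cite{He}.

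Our main result is that this cannot happen if one of two smooth domains is simply connected and either analytic or generic. The starting point is the work of Exner and Minakov \cite{EM}, see also \cite{EMP,Pa}. They cut off a thin layer along the boundary, straightened it, and compared the result with a one-dimensional operator whose potential is made of the curvature. This gives $\lambda_j(\beta)=-\beta^2-\gamma^*\beta+\OO(\beta^{2/3})$ as $\beta\to\infty$, where $\gamma^*$ is the maximal curvature. Thus one number describing the shape can be heard. We carry the same reduction out with an error $o(1)$, uniformly over the first $\OO(\sqrt\beta)$ eigenvalues, and recover the entire curvature function from it.

Several ingredients are borrowed. Effective boundary operators were developed in \cite{PP,HK,HKR}, and the Weyl formula of \cite{KKR} already contains the distribution of the curvature. Recovering a one-dimensional potential by Abel inversion from two terms of the Bohr--Sommerfeld rule is an idea of Colin de Verdi\`ere \cite{CdV2}, who treated several wells under genericity assumptions. Here the wells are separated with no such assumption by tuning $\beta$ to a resonance, a step reminiscent of the splitting of arithmetic progressions in \cite{GPPS}. We also have to show that a smooth domain isospectral to an analytic one is itself analytic.

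Two questions are left open. We do not decide whether non-congruent domains can be isospectral for one given $\beta\ne0$, although we show that for a fixed analytic pair this cannot occur once $\beta$ is large. Nor do we cover pairs of smooth domains of which neither is analytic or generic.

The results are stated in Section~\ref{s:results}. Section~\ref{s:reduction} reduces the problem to the boundary, and Section~\ref{s:wells} extracts spectral invariants from the reduced operator. The main theorem is proved in Section~\ref{s:proof}. Sequences of coupling constants are the subject of Section~\ref{s:sequence}, and exterior domains that of Section~\ref{s:exterior}.

\section{Robin problem with a varying parameter}\label{s:results}

By a smooth domain we mean a connected open set $\Omega\subset\R^2$ with a compact $C^\infty$ boundary $\Gamma$. It is bounded until Section~\ref{s:exterior}. We parametrize $\Gamma$ by arc length $s$, keeping $\Omega$ on the left, and write $\gamma$ for the signed curvature and $\gamma^*,\gamma_*$ for its maximum and minimum. Let $H_\beta$ be the operator associated with the form
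\[
q_\beta[f]=\int_\Omega|\nabla f|^2\,\d x-\beta\int_\Gamma|f|^2\,\d s\,,\qquad f\in H^1(\Omega)\,,
\]
and let $\lambda_1(\beta)\le\lambda_2(\beta)\le\dots$ be its eigenvalues. Objects belonging to a second domain $\tilde\Omega$ carry a tilde.

A \emph{well} at level $c$ is a component $w$ of $\{\gamma>c\}$ which is an arc with $\gamma'\ne0$ at both ends. It persists for nearby levels, and its \emph{action}
\[
A_w(c)=\int_{w}(\gamma-c)^{1/2}\,\d s
\]
is a smooth function of $c$. A function is \emph{flat} at a point if its Taylor series there is zero. We call a simply connected smooth domain \emph{generic} if
\begin{enumerate}[(i)]
\setlength{\itemsep}{-2pt}
\item the critical points of $\gamma$ are non-degenerate and have distinct values,
\item $A_w-A_{w'}$ is not flat at $c$ whenever $w\ne w'$ are wells at level $c$,
\item $t\mapsto\gamma(s+t)-\gamma(s'-t)$ is not flat at $t=0$ whenever $\gamma'(s)\ne0$.
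\end{enumerate}
These conditions define a dense $G_\delta$ set of boundaries in the $C^\infty$ topology, see Proposition~\ref{p:generic}. The spectral information we need is the following:
\begin{equation}\label{iso}
\max_{j\le K\sqrt\beta}\big|\lambda_j(\beta)-\tilde\lambda_j(\beta)\big|\to0\quad\text{as }\beta\to\infty,\quad\text{for every }K>0\,.
\end{equation}

\begin{theorem}\label{t:main}
Let $\Omega$ be a bounded simply connected domain which has a real-analytic boundary or is generic, and let $\tilde\Omega$ be any bounded smooth domain. If \eqref{iso} holds, then $\tilde\Omega$ is congruent to $\Omega$. In particular, this is so if $H_\beta$ and $\tilde H_\beta$ have the same eigenvalues, with multiplicities, for all $\beta$ in a set having a finite accumulation point.
\end{theorem}

\noindent When both boundaries are analytic, any sequence of strong couplings is enough.

\begin{theorem}\label{t:sequence}
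Let $\Omega,\tilde\Omega$ be non-congruent bounded simply connected domains with real-analytic boundaries. Then \eqref{iso} fails along every sequence $\beta\to\infty$, and $H_\beta$, $\tilde H_\beta$ are isospectral for at most finitely many $\beta\ge0$.
\end{theorem}

\begin{remark}{\rm
A number $\lambda<0$ is an eigenvalue of $H_\beta$ exactly when $\beta$ is an eigenvalue of the Dirichlet-to-Neumann map of $-\Delta-\lambda$, with the same multiplicity. The eigenvalues in \eqref{iso} are negative for large $\beta$, by Proposition~\ref{p:reduction} and \eqref{weyl} below. Hence the domains of Theorem~\ref{t:main} are also determined by the spectra of these maps for $\lambda<0$.}
\end{remark}

\section{Reduction to the boundary}\label{s:reduction}

For a self-adjoint operator $B$ let $N(x;B)$ be the dimension of its spectral subspace for $(-\infty,x)$. The eigenvalues of $H_\beta$ near $-\beta^2-c\beta$ are described by the comparison operator
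\[
S_{\beta,c}=-\frac{\d^2}{\d s^2}-\beta(\gamma-c)+\frac12\gamma^2-c\gamma\qquad\text{in }L^2(\Gamma)\,.
\]

\begin{proposition}\label{p:reduction}
Let $\Omega$ be a smooth domain and let $c,x$ range over a bounded set. There is a $C$ such that for all large $\beta$
\[
N(x-C\beta^{-1/2};S_{\beta,c})\le N(-\beta^2-c\beta+x;H_\beta)\le N(x+C\beta^{-1/2};S_{\beta,c})\,.
\]
\end{proposition}

\pf We may work with real functions. The middle number is the maximal dimension of a subspace on which
\[
Q[f]=q_\beta[f]+(\beta^2+c\beta-x)\|f\|_{L^2(\Omega)}^2
\]
is negative definite. Put $a=\beta^{-1/2}$ and let $u\in(0,a)$ be the distance from $\Gamma$. The contribution to $Q$ from outside this layer is non-negative. Inside we set $\varphi=(1-u\gamma)^{1/2}f$, as in \cite{EM}. With $m=(1-u\gamma)^{-2}$ and $\alpha=\beta+\gamma/2$, the part of $q_\beta$ coming from the layer equals
\[
\int_\Gamma\Big\{\int_0^a\big(m\varphi_s^2+\varphi_u^2+V\varphi^2\big)\d u-\alpha\varphi(s,0)^2+\frac{\gamma\,\varphi(s,a)^2}{2(1-a\gamma)}\Big\}\d s\,,
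\]
where
\[
V=-\frac{\gamma^2}{4(1-u\gamma)^2}-\frac{u\gamma''}{2(1-u\gamma)^3}-\frac{5u^2\gamma'^2}{4(1-u\gamma)^4}=-\frac{\gamma^2}4+\OO(a)\,.
\]
Below, norms and scalar products are those of $L^2(0,a)$ at fixed $s$. Put $y=\varphi_u+\alpha\varphi$ and $U=-\beta(\gamma-c)-\frac12\gamma^2-x$. Completing the square, we find that the layer contributes to $Q$ the amount
\begin{equation}\label{layer}
\int_\Gamma\Big\{\int_0^a m\varphi_s^2\,\d u+\|y\|^2-(\alpha+\OO(1))\varphi(s,a)^2+(U+\OO(a))\|\varphi\|^2\Big\}\d s\,.
\end{equation}
Let $\chi(s,\cdot)$ be the positive multiple of $\e^{-\alpha u}$ with norm one. Direct computation gives
\begin{equation}\label{chi}
\langle\chi,\chi_s\rangle=0\,,\quad \|\chi_s\|+\|(m-1)\chi\|\le\frac C\beta\,,\quad \int_0^a m\chi^2\,\d u=1+\frac\gamma\beta+\OO(\beta^{-2})\,.
\end{equation}
We shall compare $Q$ with the forms
\[
t_\pm[g]=\int_\Gamma\big(m_\pm g'^2+(U\pm Ca)g^2\big)\d s\,,\qquad m_\pm=1+\frac\gamma\beta\pm\frac C{\beta^2}\,.
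\]

For the lower bound write $\varphi=g\chi+\varphi^\perp$ with $g=\langle\chi,\varphi\rangle$. From
\[
\varphi(s,u)=\varphi(s,0)\,\e^{-\alpha u}+\int_0^u\e^{-\alpha(u-v)}y(s,v)\,\d v
\]
and the Young and Schwarz inequalities we get $\|\varphi^\perp\|\le\|y\|/\alpha$ and
\[
\varphi(s,0)^2\le C\alpha\big(\|\varphi\|^2+\alpha^{-2}\|y\|^2\big),\quad |\varphi(s,a)|\le\e^{-\alpha a}|\varphi(s,0)|+(2\alpha)^{-1/2}\|y\|\,.
\]
Since $\e^{-\alpha a}$ decays faster than any power of $\beta$, for large $\beta$ this yields
\[
\|y\|^2-(\alpha+\OO(1))\varphi(s,a)^2\ge\tfrac14\|y\|^2-a\|\varphi\|^2\ge\tfrac14\alpha^2\|\varphi^\perp\|^2-a\|\varphi\|^2.
\]
Next write $\varphi_s=p\chi+r$ with $r\perp\chi$, so that $p=g'-\langle\chi_s,\varphi^\perp\rangle$. By \eqref{chi},
\[
\int_0^a m\varphi_s^2\,\d u\ge\Big(1+\frac\gamma\beta-\frac C{\beta^2}\Big)p^2-\frac C\beta|p|\,\|r\|+\frac12\|r\|^2,
\]
and $p^2\ge(1-\beta^{-2})g'^2-C\|\varphi^\perp\|^2$. Enlarging $C$, we bound the integral below by $m_-g'^2-C\|\varphi^\perp\|^2$. The total coefficient of $\|\varphi^\perp\|^2$ in \eqref{layer} is then at least $\frac14\alpha^2-C\beta>0$. Hence $Q[f]\ge t_-[g]$, with $g$ depending linearly on $f$.

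For the upper bound take $\varphi=g(s)\chi(s,u)\theta(u/a)$, extended by zero. Here $\theta$ is smooth, equal to one on $[0,\frac12]$ and to zero near $1$. The cut-off causes errors smaller than any power of $\beta$. By \eqref{chi}, both $\int m\chi\chi_s\,\d u=\int(m-1)\chi\chi_s\,\d u$ and $\int m\chi_s^2\,\d u$ are $\OO(\beta^{-2})$. Hence $Q[f]\le t_+[g]$.

The negative index of $Q$ therefore lies between those of $t_+$ and $t_-$. Substituting $g=m_\pm^{-1/2}v$ gives
\[
t_\pm[g]=\int_\Gamma\Big(v'^2+\Big[\frac{(\sqrt{m_\pm})''}{\sqrt{m_\pm}}+\frac{U\pm Ca}{m_\pm}\Big]v^2\Big)\d s\,.
\]
The square bracket equals $-\beta(\gamma-c)+\frac12\gamma^2-c\gamma-x+\OO(a)$, which proves the claim. \epf

The one-dimensional Weyl law \cite[Sec.~XIII.15]{RS} states that
\begin{equation}\label{weyl}
N(x;S_{\beta,c})=\frac{\sqrt\beta}\pi\Big(\int_\Gamma(\gamma-c)_+^{1/2}\,\d s+o(1)\Big).
\end{equation}
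In particular, only $\OO(\sqrt\beta)$ eigenvalues are counted in Proposition~\ref{p:reduction}. Consequently, \eqref{iso} implies that for every $\eps>0$ and all large $\beta$
\begin{equation}\label{compare}
N(x-\eps;\tilde S_{\beta,c})\le N(x;S_{\beta,c})\le N(x+\eps;\tilde S_{\beta,c})\,,
\end{equation}
uniformly for bounded $c$ and $x$. If \eqref{iso} holds along a sequence, so does \eqref{compare}.

\section{Spectral invariants of the curvature wells}\label{s:wells}

In this section $\Omega$ is as in Theorem~\ref{t:main}, and \eqref{iso} holds at least along a sequence.

\begin{lemma}\label{l:distribution}
The functions $\gamma$ and $\tilde\gamma$ have the same distribution with respect to arc length, and $\tilde\Gamma$ is a single curve. They have the same critical values. If all zeros of $\gamma-c$ have order at most $k$, the same is true of $\tilde\gamma-c$.
\end{lemma}

\pf By \eqref{weyl} and \eqref{compare}, $\int(\gamma-c)_+^{1/2}\d s$ is the same for both domains and every $c$. Integrating against $(c-c')^{-1/2}$ over $c>c'$ gives $\frac\pi2\int(\gamma-c')_+\,\d s$, whose second derivative in $c'$ is a multiple of the distribution. The total curvature of a bounded domain with $n$ boundary curves is $2\pi(2-n)$, so $\tilde\Gamma$ is connected. Finally, the set $\{|\gamma-c|<\eps\}$ has measure $\OO(\eps^{1/k})$ if and only if all zeros of $\gamma-c$ have order at most $k$. The case $k=1$ identifies the regular values. \epf

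This settles the case of a disc, which we exclude from now on. Then $\gamma$ and $\tilde\gamma$ have finitely many critical points, all of finite order. Let $\gamma^*=c_0>c_1>\dots>c_\ell=\gamma_*$ be the common critical values and put $I_i=(c_{i+1},c_i)$.

As $c$ runs through $I_i$, each well $w=w(c)$ consists of a fixed \emph{core} $J=w\cap\{\gamma\ge c_i\}$, which is a closed arc or a point, and two monotone \emph{flanks}. Let $p_\pm(y)>0$ be the values of $|\gamma'|$ at the points of the two flanks where $\gamma=y\in I_i$. We write
\[
\rho=\frac1{p_+}+\frac1{p_-}\,,\qquad\sigma=p_++p_-\,,\qquad\tau=c_i-y\,.
\]
Besides the action we need
\[
T_w=\int_w\frac{\d s}{(\gamma-c)^{1/2}}\,,\quad M_w=\int_w(\gamma-c)^{3/2}\d s\,,\quad G_w=\int_w\frac{\gamma'^2\,\d s}{(\gamma-c)^{1/2}}\,,
\]
which satisfy $T_w=-2A_w'$ and $M_w'=-\frac32A_w$, and the \emph{shift}
\begin{equation}\label{shift}
x_w(c)=-\frac{c^2}2+\frac{6M_w(c)+G_w''(c)}{12\,T_w(c)}\,.
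\end{equation}
In terms of the Abel transform $\RR f(c)=\int_c^{c_i}(y-c)^{-1/2}f(y)\,\d y$ we have
\begin{equation}\label{abel}
T_w=\int_J\frac{\d s}{(\gamma-c)^{1/2}}+\RR\rho\,,\qquad G_w=\int_J\frac{\gamma'^2\,\d s}{(\gamma-c)^{1/2}}+\RR\sigma\,.
\end{equation}
Since $\RR^2f(c)=\pi\int_c^{c_i}f$, the transform is injective. It maps $\tau^{k-1/2}$ to a positive multiple of $(c_i-c)^k$. The functions $A_w,T_w,M_w,G_w,x_w$ are smooth on $I_i$, and analytic if $\gamma$ is. To see this, split the integrals at a level $c'$ slightly above $c$ and substitute $y=c+t(c'-c)$ below it.

We use the second-order Bohr--Sommerfeld rule in the following form \cite{HR,CdV1,CdV2}. Let $V,W$ be smooth real functions on a circle and let $0\in(\min V,\max V)$ be a regular value of $V$. As $h\to0$, the eigenvalues of $-h^2\frac{\d^2}{\d s^2}+V+h^2W$ in a fixed small neighborhood of zero coincide, with multiplicities and up to $\OO(h^4)$, with the solutions $E$ of
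\begin{equation}\label{BS}
2\!\int_w\!\sqrt{E-V}\,\d s-h^2\Big[\int_w\!\frac{W\,\d s}{\sqrt{E-V}}+\frac1{12}\frac{\d}{\d E}\int_w\!\frac{V''\,\d s}{\sqrt{E-V}}\Big]=2\pi h\Big(n+\frac12\Big).
\end{equation}
Here $w$ runs through the components of $\{V<E\}$ and $n$ through the integers. The rule is the same on the circle as on the line, because cutting the circle where $V>E$ changes these eigenvalues by exponentially small amounts.

\begin{lemma}\label{l:resonance}
Let $c\in I_i$, and let $\beta\to\infty$ and $c_\beta\to c$ along a sequence. Suppose that for each well the number $\sqrt\beta A_w(c_\beta)/\pi$ either belongs to $\Z+\frac12$ throughout the sequence, in which case we call $w$ resonant, or stays away from this set. Then each resonant well contributes one eigenvalue of $S_{\beta,c_\beta}$ tending to $x_w(c)$, and all other eigenvalues eventually leave any bounded interval.
\end{lemma}

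\pf Take $h=\beta^{-1/2}$, $V=c-\gamma$ and $W=\frac12\gamma^2-c\gamma=\frac12(\gamma-c)^2-\frac12c^2$. Integration by parts gives $\int_w\gamma''(\gamma-c)^{1/2}\d s=-\frac12G_w$, and differentiating we get $\int_w\gamma''(\gamma-c)^{-1/2}\d s=G_w'$. The square bracket in \eqref{BS} at $E=0$ is thus $T_w(c)x_w(c)$.

The operator $h^2S_{\beta,c_\beta}$ differs from $h^2S_{\beta,c}+c_\beta-c$ by $o(h^2)$ in norm. A bounded eigenvalue $x$ of $S_{\beta,c_\beta}$ therefore corresponds to $E=c-c_\beta+h^2x+o(h^2)$, and \eqref{BS} becomes
\[
x=x_w(c)+\frac{2\pi\sqrt\beta}{T_w(c_\beta)}\Big(n+\frac12-\frac{\sqrt\beta A_w(c_\beta)}\pi\Big)+o(1)\,.
\]
The claim follows. \epf

If both domains satisfy the hypothesis of this lemma, then by \eqref{compare} the shifts of their resonant wells form the same multiset. This allows us to separate the wells.

\begin{lemma}\label{l:separation}
Assume \eqref{iso} with $\beta\to\infty$ unrestricted. For every $c\in I_i$ the pairs $(A_w(c),x_w(c))$ form the same multiset for $\Omega$ and $\tilde\Omega$.
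\end{lemma}

\pf Let $A$ be any of the actions of the two domains at level $c$, and put $r_w=A_w(c)/A$. By Dirichlet's approximation theorem there are integers $n\to\infty$ such that $nr_w\to0$ modulo one for all wells of both domains. Choose $c_\beta=c$ and $\sqrt\beta=\pi(n+\frac12)/A$. Then
\[
\sqrt\beta A_w(c)/\pi=r_w\big(n+\tfrac12\big)\to r_w/2\pmod 1\,.
\]
So $w$ is resonant if $r_w$ is an odd integer, and stays away from resonance otherwise. Hence the shifts of the wells with actions $A,3A,5A,\dots$ form the same multiset for both domains. Starting from the largest action and descending, we cancel the wells with actions $3A,5A,\dots$ and obtain the claim. \epf

To follow a well through an interval we need an elementary fact.

\begin{lemma}\label{l:matching}
Let $f_1,\dots,f_n$ and $\tilde f_1,\dots,\tilde f_n$ be smooth vector-valued functions on an open interval whose values form the same multiset at each point. Suppose that each difference $f_j-f_k$ is identically zero or nowhere flat. Then $\tilde f_j=f_j$ for all $j$ after a renumbering.
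\end{lemma}

\pf The points where two non-identical functions $f_j$ agree form a discrete set. Between these points each $\tilde f_j$ equals one fixed $f_k$, by continuity. If it equals $f_k$ on the left of such a point and $f_{k'}$ on the right, then $f_k-f_{k'}$ is flat there, hence zero. Multiplicities are compared at any point outside the discrete set. \epf

We call wells $w$ of $\Omega$ and $\tilde w$ of $\tilde\Omega$ \emph{partners} on $I_i$ if $A_w=A_{\tilde w}$ and $x_w=x_{\tilde w}$ on all of $I_i$. Under the hypotheses of Theorem~\ref{t:main} the last two lemmata apply, by analyticity or by (ii). Thus the wells on each $I_i$ split into pairs of partners. Two arcs are called \emph{equivalent} if their curvature functions agree after a substitution $s\mapsto s_0\pm s$.

\begin{lemma}\label{l:slopes}
Let $w,\tilde w$ be partners on $I_i$. Suppose that both cores are points, or that the cores are equivalent arcs with non-critical endpoints. Then $\{p_+(y),p_-(y)\}=\{\tilde p_+(y),\tilde p_-(y)\}$ for every $y\in I_i$.
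\end{lemma}

\pf The core terms in \eqref{abel} are the same for both wells. So $T_w=T_{\tilde w}$ gives $\rho=\tilde\rho$, and hence $M_w=M_{\tilde w}$. By \eqref{shift}, the function $\RR(\sigma-\tilde\sigma)=G_w-G_{\tilde w}$ is affine, which means that
\[
\sigma-\tilde\sigma=b_1\tau^{-1/2}+b_2\tau^{1/2}.
\]
We claim that the left-hand side is $o(\tau^{1/2})$ as $\tau\to0$. If the cores are arcs, it is flat, because the curvatures have the same Taylor series at corresponding endpoints. If they are points, they are maxima of finite order. Then $\sigma=\OO(\tau^{1/2})$ and $p_+/p_-\to1$, so that $\sigma\rho\to4$. Likewise $\tilde\sigma\tilde\rho\to4$. Thus $\tilde\sigma/\sigma\to1$, and the claim holds again.

We conclude that $\sigma=\tilde\sigma$. The numbers $p_\pm$ are determined by their sum $\sigma$ and their product $\sigma/\rho$. \epf

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

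We first reduce the last assertion to \eqref{iso}. The operators $H_\beta$ form a self-adjoint holomorphic family of type (B) with compact resolvent. Their eigenvalues can therefore be arranged in real-analytic branches defined for all $\beta\in\R$, see \cite[Secs.~VII.3--4]{Kato}. Let $\beta_0$ be the accumulation point. Finitely many branches of the two families pass through a given point $(\beta_0,\lambda_0)$. Non-identical ones take different values for $\beta\ne\beta_0$ close to $\beta_0$. Isospectrality at one such $\beta$ shows that the two families have the same branches through this point, with the same multiplicities. Hence the spectra agree for every $\beta$.

It remains to prove that \eqref{iso} implies $\tilde\gamma(s)=\gamma(s_0\pm s)$ for all $s$. The boundaries, and with them the domains, are then congruent.

\subsection*{Two analytic boundaries}

Take a pair of partners on $I_0$. Their cores are points. By Lemmata~\ref{l:slopes} and \ref{l:matching} we have $\tilde p_\pm=p_\pm$ on $I_0$, possibly after exchanging the labels. On a flank, the distance from the core to the point where the curvature equals $y$ is $\int_y^{c_0}\d y'/p_\pm(y')$. So $\tilde\gamma(s)=\gamma(s_0\pm s)$ on an interval, and by analyticity everywhere. Note that a single pair of partners on $I_0$ was sufficient.

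\subsection*{Analyticity of the second boundary}

Now let $\gamma$ be analytic and $\tilde\gamma$ only smooth. We show that $\tilde\gamma$ is analytic, so that the previous step applies.

By a Puiseux series in $\tau$ we mean a convergent Laurent series in some $\tau^{1/k}$ with finitely many negative powers. Call a function on $I_i$ \emph{tame} if it is analytic and is given near each endpoint by a Puiseux series in the distance from that endpoint. The slopes $p_\pm$ of $\gamma$ are tame. We prove by induction on $i$ that the slopes $\tilde p_\pm$ are tame as well.

Let $w,\tilde w$ be partners on $I_i$. Then $T_w=T_{\tilde w}$ and $M_w-M_{\tilde w}$ is constant, so by \eqref{shift} the difference $G_w-G_{\tilde w}$ is a polynomial. For $z>c_i$ we have the elementary identity
\[
(z-c)^{-1/2}=\RR\big[\Phi(z,\cdot)\big](c)\,,\qquad\Phi(z,y)=\frac1\pi\,\frac{(z-c_i)^{1/2}}{(c_i-y)^{1/2}(z-y)}\,.
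\]
Inverting \eqref{abel} we thus obtain, with a polynomial $P$,
\begin{align*}
\tilde\rho(y)&=\rho(y)+\int_J\Phi(\gamma,y)\,\d s-\int_{\tilde J}\Phi(\tilde\gamma,y)\,\d s\,,\\
\tilde\sigma(y)&=\sigma(y)+\int_J\gamma'^2\,\Phi(\gamma,y)\,\d s-\int_{\tilde J}\tilde\gamma'^2\,\Phi(\tilde\gamma,y)\,\d s+\tau^{-1/2}P(\tau)\,.
\end{align*}
The integrals are analytic for all $y<c_i$, and they vanish if $i=0$. So only the behavior as $\tau\to0$ has to be examined.

Fix a small $\delta>0$. The parts of the cores where the curvature exceeds $c_i+\delta$ contribute $\tau^{-1/2}$ times a function holomorphic at $\tau=0$. The remaining parts lie on flanks belonging to $I_{i-1}$, whose slopes are tame by the induction hypothesis. Taking the curvature minus $c_i$ as the variable $\zeta$, we write their contribution as $\tau^{-1/2}$ times a finite sum of integrals
\[
\int_0^\delta\frac{\zeta^rF(\zeta)}{\zeta+\tau}\,\d\zeta=F(-\tau)\int_0^\delta\frac{\zeta^r\,\d\zeta}{\zeta+\tau}+\int_0^\delta\zeta^r\,\frac{F(\zeta)-F(-\tau)}{\zeta+\tau}\,\d\zeta\,.
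\]
Here $r\in(-1,0]$ is rational and $F$ is holomorphic near $\{|\zeta|\le\delta\}$. The last integral is holomorphic at $\tau=0$. Up to a holomorphic function, the preceding one is a multiple of $\tau^r$ if $r<0$ and is $-\log\tau$ if $r=0$.

Consequently, $\tilde\rho$ and $\tilde\sigma$ have the form $F_1(\tau)+F_2(\tau)\log\tau$ with Puiseux series $F_1,F_2$. But $\tilde\gamma$ is smooth and its critical points have finite order. Hence $\tilde\rho$ and $\tilde\sigma$ have complete asymptotic expansions in fractional powers of $\tau$, without logarithms. This forces $F_2=0$, so $\tilde\rho$ and $\tilde\sigma$ are tame.

It follows that $(\tilde p_+-\tilde p_-)^2=\tilde\sigma^2-4\tilde\sigma/\tilde\rho$ is tame. A smooth real function with a tame square is tame. Indeed, unless it vanishes identically, its zeros have finite order and can be divided out, and its sign is constant near the endpoints. Thus $\tilde p_\pm$ are tame, which completes the induction.

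On each flank $\d s/\d y=\pm1/\tilde p$, where $\tilde p$ is its slope. So $\tilde\gamma$ is analytic inside the flank, and near an end $s_1$ it is a Puiseux series in $|s-s_1|$. Smoothness excludes fractional powers and makes the series on the two sides of $s_1$ agree. The closed flanks cover $\tilde\Gamma$, so $\tilde\gamma$ is analytic.

\subsection*{Generic boundaries}

Let $\Omega$ be generic. We first check that $\tilde\gamma$ satisfies (i). Its critical points are non-degenerate by Lemma~\ref{l:distribution}. There is a local minimum at level $c_i$ exactly when the measure of $\{c_i<\gamma<c_i+\eps\}$ is not $\OO(\eps)$, and similarly for maxima. Hence all critical points of $\tilde\gamma$ at level $c_i$ have the same type as the single critical point of $\gamma$ there. Their number equals the absolute change in the number of wells across $c_i$, so it is one by Lemma~\ref{l:separation}.

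We prove by induction on $i$ that the components of $\{\gamma>c_i\}$ and $\{\tilde\gamma>c_i\}$ can be paired into equivalent arcs. For $i=0$ both sets are empty. For $i=\ell$ the claim is the theorem. Assume it for some $i<\ell$ and let $w,\tilde w$ be partners on $I_i$. There are three cases. They are distinguished by the behavior of the action as $c\uparrow c_i$, so both partners fall into the same one.

\begin{enumerate}[(a)]
\item $A_w\to0$. Both cores are points.

\item $T_w\to\infty$. Each core contains the local minimum at level $c_i$. It is the closure of the union of the only two components having a critical endpoint. The pairing of the induction hypothesis matches these components and their critical endpoints. So the cores are equivalent.

\item Neither (a) nor (b) holds. The interiors of $J$ and $\tilde J$ are then wells at level $c_i$, and their actions are smooth across $c_i$. By the induction hypothesis the interior of $\tilde J$ is equivalent to a well $w'$ of $\gamma$ at level $c_i$. The action of $\tilde w$ equals $A_{w'}$ just above $c_i$ and $A_w$ below it. So $A_w-A_{w'}$ is flat at $c_i$, and by (ii) the well $w'$ is the interior of $J$. Again the cores are equivalent.
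\end{enumerate}

In cases (b) and (c) the endpoints of the cores are non-critical, by (i). Thus Lemma~\ref{l:slopes} always applies. By (iii), $p_+-p_-$ is nowhere flat in $I_i$. Lemma~\ref{l:matching} then gives either $\tilde p_\pm=p_\pm$ or $\tilde p_\pm=p_\mp$ on all of $I_i$.

In case (a) either alternative makes the wells equivalent. In cases (b) and (c), label the flanks of $\tilde w$ according to the equivalence of the cores. Then $\tilde p_\pm$ and $p_\pm$ have the same Taylor series at $c_i$, while those of $p_+$ and $p_-$ differ by (iii). So $\tilde p_\pm=p_\pm$, and the equivalence extends along the flanks. Letting $c\downarrow c_{i+1}$ we obtain the claim for $i+1$. \epf

It remains to justify the word generic.

\begin{proposition}\label{p:generic}
Conditions (i)--(iii) hold on a dense $G_\delta$ subset of the space of smooth embedded closed curves. They hold for every analytic curve satisfying (i).
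\end{proposition}

\pf Let $\gamma$ be analytic and satisfy (i). If (iii) failed, $\gamma$ would be invariant under a reflection of the parameter circle. Such a reflection fixes two points. By the four-vertex theorem it would move some critical point, contradicting (i).

If (ii) failed, two wells would have identical actions near some level. Raise the level until one of them first meets a critical point. By (i) the other does not. For the first well $A\to0$ or $T\to\infty$, whereas the second keeps a positive action and a finite $T$. This contradicts the identity of the two analytic actions.

Condition (i) is open, and it is dense by multijet transversality. Analytic curves are dense, so the generic curves are dense too.

Finally, fix $n$. The curves violating (iii) at a point with $|\gamma'(s)|\ge1/n$ form a closed set, by compactness. So do the curves violating (ii) with $|\gamma'|+|\gamma-c|\ge1/n$ on $\bar w\cup\bar w'$, since such wells converge to distinct wells and the derivatives of their actions converge. The union over $n$ contains all violations of (ii) and (iii), which gives the $G_\delta$ property. \epf

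\section{Isospectrality along a sequence of couplings}\label{s:sequence}

We now prove Theorem~\ref{t:sequence}. An infinite subset of $[0,\infty)$ either has a finite accumulation point, a case covered by Theorem~\ref{t:main}, or is unbounded. So it is enough to assume \eqref{iso} along a sequence $\beta\to\infty$ and to find one pair of partners on $I_0$. Since $\beta$ can no longer be tuned, we tune the level instead.

The actions of the wells of both domains are analytic on $I_0$ and tend to zero at $c_0$. Let $A$ be one of them. Call $w$ \emph{commensurable} if $A_w=r_wA$ with a rational constant $r_w$, and let $D$ be a common denominator of these constants. For any other well the analytic function $\omega_w=A_w'/A'$ is not a rational constant. Hence, for $c\in I_0$ outside a countable set, all these numbers $\omega_w(c)$ are irrational. Fix such a $c$.

For an integer $n$ define $c(n)$ by $\sqrt\beta A(c(n))=\pi(n+\frac12)$. Choose a multiple $n_\beta$ of $D$ such that $c(n_\beta)\to c$, and consider $n=n_\beta+Dj$ with $0\le j<L$ and $L$ fixed. For a commensurable well,
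\[
\sqrt\beta A_w(c(n))/\pi\equiv r_w/2\pmod1\,.
\]
For any other well,
\[
\sqrt\beta A_w(c(n))/\pi=\theta_w(\beta)+jD\,\omega_w(c)+o(1)\,,
\]
with $\theta_w(\beta)$ independent of $j$. An irrational rotation is equidistributed uniformly in its starting point. We can therefore fix a small $\delta>0$ and a large $L$ so that for every large $\beta$ some $j<L$ keeps all the latter numbers at distance at least $\delta$ from $\Z+\frac12$.

Apply Lemma~\ref{l:resonance} with the corresponding $c_\beta=c(n)$. The resonant wells are those whose action is identically an odd multiple of $A$. Their shifts at $c$ thus form the same multiset for both domains. Descending from the largest action, as in Lemma~\ref{l:separation}, we conclude that the same holds for the wells whose action is identically $A$, for all but countably many $c$.

There are finitely many wells, so some pair $w,\tilde w$ with action $A$ satisfies $x_w(c)=x_{\tilde w}(c)$ for uncountably many $c$. By analyticity they are partners on $I_0$. The step on two analytic boundaries in Section~\ref{s:proof} now shows that the domains are congruent, a contradiction. \epf

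\section{Exterior of an obstacle}\label{s:exterior}

Let $\Omega$ now be the exterior of a smooth Jordan curve. We keep the convention that $\Omega$ lies on the left, so that $\gamma\le0$ for a convex obstacle, and we define genericity by (i)--(iii) for this $\gamma$. The essential spectrum of $H_\beta$ is $[0,\infty)$, and the data are the bound state energies.

\begin{theorem}
Let $\Omega$ be the exterior of an analytic or generic Jordan curve, and let $\tilde\Omega$ be any unbounded smooth domain. If $H_\beta$ and $\tilde H_\beta$ have the same negative eigenvalues, with multiplicities, for all large $\beta$, then the domains are congruent. If both boundaries are analytic, a sequence $\beta\to\infty$ is sufficient.
\end{theorem}

\pf The proof of Proposition~\ref{p:reduction} uses only the compactness of $\Gamma$, so \eqref{compare} holds. An unbounded domain with $n$ boundary curves has total curvature $-2\pi n$, so Lemma~\ref{l:distribution} again shows that $\tilde\Gamma$ is connected. The remaining arguments use only \eqref{compare} and the two curvature functions. \epf

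\begin{example}{\rm
The comparison operator can be tested on the exterior of a disc of radius $R$. Here $\gamma=-1/R$, and for $c=-1/R$ we get $S_{\beta,c}=-\frac{\d^2}{\d s^2}-\frac1{2R^2}$. Proposition~\ref{p:reduction} gives, for each fixed $n\in\Z$, the eigenvalue
\[
-\beta^2+\frac\beta R+\frac{n^2-\frac12}{R^2}+\OO(\beta^{-1/2})\,.
\]
This matches the expansion $-\big(\beta-\frac1{2R}\big)^2+\big(n^2-\frac14\big)R^{-2}+\OO(\beta^{-1})$ derived in \cite{EM} from modified Bessel functions.}
\end{example}

\end{document}
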